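\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\ct}{\mathbin{\lrcorner}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Non-zero constant holomorphic sectional curvature]{Compact Hermitian manifolds with non-zero constant holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact Hermitian manifold whose Chern holomorphic sectional curvature is a non-zero constant is K\"ahler. This settles the non-zero case of the constant holomorphic sectional curvature conjecture for the Chern connection in every dimension. In particular, when the constant is positive, the manifold is complex projective space with a Fubini--Study metric.
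\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

The curvature tensor of a K\"ahler metric can be recovered from its holomorphic sectional curvature. Hence a complete K\"ahler manifold on which this function is constant is a \emph{complex space form}: it is covered by $\C\PP^n$, $\C^n$ or the ball, with a standard metric. For a general Hermitian metric the holomorphic sectional curvature controls only one component of the Chern curvature. It has long been asked whether compactness makes up for the missing components.

\begin{conjecture}\label{conj}
Let $(M^n,g)$ be a compact Hermitian manifold whose Chern holomorphic sectional curvature is a constant $c$. If $c\neq0$, then $g$ is K\"ahler. If $c=0$, then $g$ is Chern flat.
\end{conjecture}

For surfaces this is due to Balas--Gauduchon \cite{BG} and Apostolov--Davidov--Mu\v{s}karov \cite{ADM}. In higher dimensions it has been verified for twistor spaces \cite{DGM}, locally conformally K\"ahler manifolds \cite{CCN,HW}, and metrics with parallel Bismut torsion \cite{CZ1,Wang,WZ}. Following H.~Chen and Nie \cite{CN}, S.~Chen and Zheng \cite{CZ1} formulated the question for a two-parameter family of metric connections, and answered it for several classes of manifolds.

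Three recent papers go beyond special classes of metrics. Qin and Tian \cite{QT1} proved that a Hermitian threefold with constant $c\neq0$ is K\"ahler. They obtained the same conclusion for balanced fourfolds, and in higher dimensions under rank conditions on the derivative of the torsion. They also showed that the statement for $c=0$ fails when $n\geq7$, while Chen and Zheng \cite{CZ2} proved it for $n=3$. Finally, Qin and Tian \cite[Corollary 1.2]{QT2} settled the case $c<0$ by way of the ampleness of the canonical bundle of a compact hyperbolic manifold. That route is not available when $c>0$, and this case has remained open for every $n\geq4$. Our main result settles it.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a compact connected Hermitian manifold whose Chern holomorphic sectional curvature is a constant $c\neq0$. Then $g$ is K\"ahler. In particular, if $c>0$, then $(M^n,g)$ is holomorphically isometric to $\C\PP^n$ with a multiple of the Fubini--Study metric.
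\end{theorem}

For $n\leq3$ we rely on \cite{BG,ADM,QT1}. For $n\geq4$ our proof does not depend on the sign of $c$, so it also gives a new proof of the negative case. Compactness is used only in the last step. Without it we obtain the following.

\begin{theorem}\label{local}
Let $(M^n,g)$, $n\geq4$, be a connected Hermitian manifold whose Chern holomorphic sectional curvature is a constant $c\neq0$. If $g$ is not K\"ahler, then $TM$ has a proper non-zero holomorphic subbundle which is orthogonal to all values of the Chern torsion.
\end{theorem}

We do not treat the case $c=0$, or connections other than the Chern connection.

The proof runs as follows. After complexification, the metric gives a holomorphic frame on a slice, and the curvature gives a projection $P\colon V\otimes V\to S^2V$. The skew part of $P$ and its Bianchi identities are also the starting point of \cite{QT1}. We integrate these identities around triangles (\S2), and we show by averaging that $P$ is, on generic subspaces, as non-degenerate as ordinary symmetrization (\S3). These two facts leave only two possibilities for a non-zero torsion (\S4). The first is excluded by a local computation, and the second by an argument with the Atiyah class in the spirit of Bott's vanishing theorem (\S5).

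\section{Preliminaries}

Let $(M^n,g)$ be connected, with constant holomorphic sectional curvature $c\neq0$. The Chern connection $\nabla$ has $\Gamma^p_{ik}=g^{p\bar m}\partial_ig_{k\bar m}$ and $R_{i\bar jk\bar m}=-g_{p\bar m}\partial_{\bar j}\Gamma^p_{ik}$. By polarization, the hypothesis says that
\[
R(l,\bar m,l,\bar m)=c\,g(l,\bar m)^2\qquad(l,m\in T^{1,0}M).
\]
This is an analytic system for $g$ whose second order part has constant coefficients and injective symbol. Applying the adjoint of that part gives a determined elliptic system, so $g$ is real analytic \cite{Mo}.

In a chart we may therefore replace $\bar z$ by an independent variable $\zeta$. Fix $z$, let $Z$ be the domain of $\zeta$, and put $V=T^*_zM$. The forms $\theta_i=g_{i\bar k}(z,\zeta)\,d\zeta^k$ make up a $V$-valued holomorphic coframe $\theta$ on $Z$. Here and below, $d$ acts in $\zeta$. For $a\in V$ let $X_a$ be the vector field with $\theta(X_a)=a$. Define a bracket $C(a,b)=[a,b]$ on $V$, depending on the point, by $[X_a,X_b]=X_{[a,b]}$. Then $d\theta=-C$, and $g$ is K\"ahler exactly when $C\equiv0$. When $X_k$ is applied to a tensor, its arguments are held fixed. The Jacobi identity for vector fields reads
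\begin{equation}\label{jac}
\sum_{\rm cyclic}\big(X_k[a,b]+[k,[a,b]]\big)=0.
\end{equation}

Write $ab=\frac12(a\otimes b+b\otimes a)$. Define $A\colon Z\to\Hom(V,S^2V)$ and $P$ by
\[
(Ab)(l,l)=-c^{-1}\Gamma^p_{ik}\,b_p\,l^il^k,\qquad P(a,b)=(X_aA)b .
\]
Thus $P(a,b)(l,l)=c^{-1}R(l,X_a,l,X_b)$, and our hypothesis becomes
\begin{equation}\label{proj}
P(a,a)=a^2 .
\end{equation}
So $P\colon V\otimes V\to S^2V$ is a projection. We denote its kernel by $K$. The tensor $X_kP(i,j)$ is skew in $i,j$, and $X_kP(i,j)-X_iP(k,j)=P([k,i],j)$. Solving these equations gives a form of the second Bianchi identity (compare \cite{QT1,CZ2}):
\begin{equation}\label{trans}
\begin{gathered}
2X_kP(i,j)=P([k,i],j)-P([k,j],i)-P([i,j],k),\\
X_aP(b,a)=P([a,b],a).
\end{gathered}
\end{equation}
The dependence on $z$ will enter as follows. If $l$ is a local holomorphic vector field on $M$, put $\theta_l=l^i\theta_i$ and $\lambda=\nabla_ll\in V^*$. Then
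\begin{equation}\label{zder}
\partial_l(\theta_l)=\theta_\lambda,\qquad X_a\lambda(b)=-c\,P(a,b)(l,l).
\end{equation}

Fix a base point $o\in Z$, and let $t\mapsto\exp(tu)$ be the integral curve of $X_u$ through $o$. Along it, solve $\Psi'=\Psi\circ[u,\cdot]$ with $\Psi(0)=1$, and set
\[
J_u=\int_0^1\Psi(t)\,dt,\qquad L_u=J_u^{-1}-1 .
\]
Then $J_uu=u$, and
\begin{equation}\label{taylor}
L_uw=-\tfrac12[u,w]+\tfrac1{12}[u,[u,w]]-\tfrac16X_u[u,w]+O(|u|^3).
\end{equation}
For small $u,w$ there is a unique small $v$ such that the time one flow of $X_v$ takes $\exp u$ to $\exp w$. Write $v=w-u+\delta(u,w)$. The function $\delta$ is skew, and it vanishes when $u$ and $w$ are proportional. Put
\[
\alpha(u,w)=J_u(w+\delta(u,w))-w=J_u(\delta(u,w)-L_uw),
\]
and let $V^0\subset V$ be the span of all the $\alpha(u,w)$.

\begin{lemma}\label{triangle}
At the point $o$ we have $\delta(u,w)^2=P(\alpha(u,w),u)+P(\alpha(w,u),w)$.
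\end{lemma}

\begin{proof}
By \eqref{trans}, the value of $P(\xi,u)$ at $\exp(tu)$ is the value of $P(\Psi(t)\xi,u)$ at $o$. Integrating $(X_uA)\xi=2u\xi-P(\xi,u)$ gives
\[
(A(\exp u)-A(o))\xi=2u\xi-P(J_u\xi,u).
\]
Integrating \eqref{proj} along $X_v$ gives $(A(\exp w)-A(\exp u))v=v^2$. Hence
\[
\delta^2-(w-u)^2=P(J_uv,u)-P(J_wv,w).
\]
Now add $(w-u)^2=P(w-u,w-u)$.
\end{proof}

\section{Projections onto the symmetric square}

In this section $P\colon V\otimes V\to S^2V$ is an arbitrary projection with kernel $K$, and $P_0$ is symmetrization. Everything applies equally to the projection $(a,b)\mapsto P(b,a)$.

\begin{lemma}\label{average}
The average over $U\in U(n)$ of any minor of $U^{-1}PU$ is the corresponding minor of $P_0$.
\end{lemma}

\begin{proof}
Since $P$ is the identity on $S^2V$, adding columns from $S^2V$ turns any minor into a maximal one. Let $N=\dim S^2V$. The average of $\Lambda^N(U^{-1}PU)$ is an equivariant map
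\[
\bigoplus_k\Lambda^{N-k}(S^2V)\otimes\Lambda^k(\Lambda^2V)\longrightarrow\Lambda^N(S^2V).
\]
Its $k$-th component amounts to an equivariant map $\Lambda^k(\Lambda^2V)\to\Lambda^k(S^2V)$. In Frobenius notation, the constituents of these two modules have the forms $(a_1,\dots,a_r\mid a_1+1,\dots,a_r+1)$ and $(a_1+1,\dots,a_r+1\mid a_1,\dots,a_r)$ respectively \cite[\S2.3]{We}. So the components with $k\geq1$ vanish, and the average is $\Lambda^NP_0$.
\end{proof}

We will use Castelnuovo's classical bound. If an irreducible cone of dimension $d$ spans a space of dimension $m$, then the squares of its elements span at least $dm-\binom d2$ dimensions.

\begin{lemma}\label{generic}
Let $V_k\subset V$ be a generic subspace of dimension $k$.
\begin{enumerate}
\item[(a)] $\dim K\cap(V\otimes V_k)\leq\binom k2$. In particular $P(\cdot,a)$ is injective for generic $a$.
\item[(b)] For $k=1,2$ and every subspace $E\neq0$,
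\[
\dim\{\rho\in V\otimes V_k: P\rho\in S^2E\}\leq k\dim E .
\]
\item[(c)] Only finitely many lines $\C\omega$ satisfy $\omega^2\in P(V,V_1)$. An irreducible cone whose squares lie in $P(V,V_2)$ has dimension at most $3$, and is a linear space if its dimension is $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V=V_k\oplus V'$, then $P_0$ maps $(V\otimes V_k)\oplus S^2V'$ onto $S^2V$ with kernel $\Lambda^2V_k$. By Lemma \ref{average}, $P$ is also onto for a generic pair $(V_k,V')$. So $\{\rho\in V\otimes V_k:P\rho\in S^2V'\}$ has dimension $\binom k2$, which proves (a). Given $E$, choose $V'$ also transverse to $E$. For $k=1,2$ the codimension of $S^2(E\cap V')$ in $S^2E$ is $k\dim E-\binom k2$, which proves (b). Part (c) follows from (b) and Castelnuovo's bound.
\end{proof}

Call a subspace $E$ \emph{tight} if $0\neq E\neq V$ and $P(E,V)\subset S^2E$.

Let $\cS$ be the tautological bundle on the Grassmannian of planes $\pi\subset V$, where now $n\geq4$. Recall that $\cS$ and $S^2\cS(1)$ have no non-zero sections, and that the sections of $\cS(1)$ are $a\wedge b\mapsto\eta(a)b-\eta(b)a$ with $\eta\in V^*$. For a linear map $\Phi$ defined on $\ker\eta$ we write $(\eta\wedge\Phi)(a,b)=\Phi(\eta(a)b-\eta(b)a)$. The \emph{left support} of a set of tensors is the smallest $E$ such that the set lies in $E\otimes V$.

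\begin{lemma}\label{kernel}
Suppose that $K\cap(V\otimes\pi)=\C k_\pi\neq0$ for generic $\pi$, and let $E$ be the left support of these $k_\pi$. Then either $E$ is tight, or $K=(G\otimes1)\Lambda^2V$ for some $G\in GL(V)$.
\end{lemma}

\begin{proof}
Regard $k_\pi$ as a section of $V\otimes\cS(j)$, $j\geq1$, with no divisorial zeros. Put $t=\dim E$. Since $P(E,V)\supset S^2E$, these two spaces are equal as soon as the $k_\pi$ span $tn-\binom{t+1}2$ dimensions.

If $j=1$, then $k_\pi=Ga\otimes b-Gb\otimes a$ with $\im G=E$. These tensors span $\binom n2-\binom{n-t}2=tn-\binom{t+1}2$ dimensions, and we are done.

Suppose that $k_\pi=u\otimes v$ has rank one. The set of $[v]$ for which $P(\cdot,v)$ is not injective meets a generic line exactly once. So $v$ ranges over a hyperplane $H$, and $u=u(v)$ is given by $t$ independent forms on $H$ of equal degree. We may assume that their leading monomials are strictly increasing. Multiply these monomials by the $n-1$ variables. Two of them have at most one such multiple in common, so the $i$-th contributes at least $\max(n-i,1)$ new monomials. This gives the required dimension. It also shows that $t<n$, because $\dim K=\binom n2$.

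Finally let $k_\pi$ have rank two, with $j\geq2$. Take a generic $V_3$ and a generic $a\in V_3$. On the pencil $\pi=\spn(a,b)\subset V_3$ we have $k_\pi\equiv\xi(b)\otimes b$ modulo $V\otimes a$. Here $\xi$ has degree $j-1$ on $V_3/a$ and has no zeros. It generates the kernel of the matrix pencil $P(\cdot,b)\colon V\to S^2V/P(V,a)$. By Kronecker's normal form its $j$ coefficients are independent, so the $\xi(b)\otimes b$ span at least $j+1$ dimensions. By Lemma \ref{generic}(a), $j=2$, and these $k_\pi$ span the $3$-dimensional space $K\cap(V\otimes V_3)$.

If $a\notin\pi'\subset V_3$, reduction modulo $V\otimes a$ does not change the left support of $k_{\pi'}$. For generic $\pi'$ this support is therefore the plane spanned by the $\xi(b)$. So the left support of $k_\pi$ is constant, and $t=2$. Now $P(E,\pi)$ and $P(E,V_3)$ both have dimension $3$. Hence $P(E,\pi)$ is constant too, and $P(E,V)=S^2E$.
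\end{proof}

\section{The local structure}

\begin{proposition}\label{structure}
Assume $n\geq4$ and $C\not\equiv0$. Then one of the following holds on a non-empty open set of points $(z,\zeta)$.
\begin{enumerate}
\item[(I)] $C=\eta\wedge\Pi\neq0$, where $\Pi^2=\Pi$ and $\eta\Pi=0$, and $X_kC=2\eta(k)C$ for all $k$.
\item[(II)] $V^0$ contains a tight subspace.
\end{enumerate}
\end{proposition}

The proof occupies this section. We shrink the open set freely, so that all dimensions and ranks below are constant. The plane $\pi$, and the vector $a\in\pi$, are generic unless stated otherwise.

Fix an area form $\langle\,,\rangle$ on $\pi$, and a basis $a,b$ with $\langle a,b\rangle=1$. For $\rho=\sum\xi_i\otimes v_i\in V\otimes\pi$ and $w\in\pi$ put $\rho_w=\sum\langle v_i,w\rangle\xi_i$. For $u,w\in\pi$ write
\[
\delta(u,w)=\langle u,w\rangle D(u,w),\qquad L_uw=\langle u,w\rangle D_u .
\]
The function $D=D(u,w)$ is holomorphic and symmetric. By Lemma \ref{triangle}, $P$ maps
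\[
J_u(D-D_u)\otimes u-J_w(D-D_w)\otimes w
\]
to $\langle u,w\rangle D^2$. By Lemma \ref{generic}(a), this tensor vanishes when $u$ and $w$ are proportional. In particular $D(u,0)=D_u$. Dividing by $\langle u,w\rangle$ we obtain a holomorphic $\rho=\rho(u,w)\in V^0\otimes\pi$ with
\begin{equation}\label{rho}
P\rho=D^2,\qquad \rho_w=J_u(D-D_u).
\end{equation}
Put $\tau_w=-\frac12[w,\cdot]$ and $\tau=\tau_ab\neq0$. By \eqref{taylor}, $D_w=\tau+x_w+O(|w|^2)$, where
\begin{equation}\label{x}
x_w=\tfrac1{12}[w,[a,b]]-\tfrac16X_w[a,b].
\end{equation}
Taking $u=0$ in \eqref{rho} gives $\rho(0,0)_w=x_w$, so that
\begin{equation}\label{gauss}
\rho(0,0)=x_b\otimes a-x_a\otimes b,\qquad \tau^2=P(x_b,a)-P(x_a,b).
\end{equation}

Suppose that $C$ has the algebraic form in (I). Then $[k,[a,b]]=\eta(k)[a,b]$, which has zero cyclic sum. If also $x_w=-\tau_w\tau$, then $X_k[a,b]-2\eta(k)[a,b]$ is alternating by \eqref{x}, and hence zero by \eqref{jac}. So these two properties imply (I).

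\subsection*{The non-injective case}
Suppose that $P$ is not injective on $V^0\otimes\pi$. By Lemma \ref{kernel}, either (II) holds or $K=(G\otimes1)\Lambda^2V$. In the latter case $(G^{-1}\otimes1)(D_w\otimes D_w-\rho(0,w))$ is skew. If $\tau\notin\pi$, then for small $w$ this says that
\[
v:=G^{-1}D_w\in\pi,\qquad G^{-1}(D_w-\tau)\in\langle v,w\rangle D_w+\C w .
\]
The left side of the second relation lies in $\pi$, so $\langle v,w\rangle=0$ and $D_w\in\C Gw$. Letting $w\to0$ in two different directions gives $\tau=0$, a contradiction.

Thus $\tau\in\pi$, that is, $C=\eta\wedge\id$. This has the algebraic form in (I), with $\im\Pi=\ker\eta$. From $d^2\theta=0$ we get $d\eta=0$. By \eqref{x}, $w\mapsto x_w$ is then a traceless endomorphism of $\pi$. So $\rho(0,0)$ is symmetric, and equals $\tau\otimes\tau$. This gives $x_w=-\tau_w\tau$, and (I) holds.

\subsection*{The injective case}
From now on $P$ is injective on $V^0\otimes\pi$. We write $q\mapsto\rho(q)$ for the inverse map. Then \eqref{rho} becomes
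\begin{equation}\label{FE}
D=D_u+(1+L_u)\rho_w(D^2),\qquad D_w=\tau+\rho_w(D_w^2).
\end{equation}
In particular $D_w$ is an algebraic function of $w$. Let $\Delta$ be the Zariski closed cone generated by all the $D_w$, and let $\Delta_a$ be the one generated by the curve $D_{ta}$. Both are irreducible. Put $E=E_\pi=\spn\Delta$. By Lemma \ref{generic}(c), $\dim\Delta\leq3$.

\begin{lemma}\label{liouville}
Suppose that, for generic base point, $\pi$ and $a$, we have $\rho_a(\omega^2)\neq0$ for all non-zero $\omega\in\Delta_a$. Then $L_a+L_a^2=\tau_a$, and $\tau_a$ is diagonalizable.

Let $b_1,\dots,b_m$ be the non-zero components of $b$ in the eigenspaces of $\tau_a$ with non-zero eigenvalue, and let $F$ be their span. Then $\Delta_a$ spans $F$, as do the vectors $D_{ta}-\tau$. The squares of $\Delta_a$ span $S^2F$, and
\[
\rho_a(b_i^2)=-b_i,\qquad \rho_a(b_ib_j)=0\quad(i\neq j).
\]
\end{lemma}

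\begin{proof}
The vector $\omega=L_{ta}b=tD_{ta}$ satisfies $\omega=t\tau+\rho_a(\omega^2)$. On every branch it lies in $\Delta_a$, so $|\omega|^2=O(|\omega|+|t|)$. Let $b$ run through a generic basis. We see that $L_{ta}$ is algebraic in $t$, and is $O((1+|t|)^{1/2})$ on its whole Riemann surface.

Put $I(t)=tJ_{ta}$ and $N_s(t)=(t-s)(I(t)-I(s))^{-1}$. Then $N_0=1+L_{ta}$. Up to a right factor independent of $t$, $N_s$ is the same object for the base point $\exp(sa)$. So it obeys the same bound for small $s$. The identity
\[
N_s-\frac{t-s}{t}N_0=\frac1tN_sI(s)N_0
\]
now shows that $N_s-N_0$ is bounded, hence independent of $t$. Differentiating at $s=0$, we find that $(N_0^2-N_0)/t$ is constant. Its value at $t=0$ is $\tau_a$.

Thus $L_{ta}=\frac12(\sqrt{1+4t\tau_a}-1)$. A non-trivial Jordan block would give a finite pole or at least linear growth, so there is none. If $b_i$ has eigenvalue $\nu_i$, then $\omega=\sum f_i(t)b_i$ with $f_i+f_i^2=\nu_it$. Hence $\rho_a(\omega^2)=\omega-t\tau=-\sum f_i^2b_i$. The functions $f_if_j$ with $i\leq j$ are linearly independent, and the remaining claims follow.
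\end{proof}

If $\dim\Delta=1$, the lemma applies, and $\tau_a$ has a single non-zero eigenvalue $\lambda(a)$. This is a constant multiple of $\tr\tau_a$, so it is linear in $a$. We have $\tau_a^2=\lambda(a)\tau_a$ and $x_w=-\tau_w\tau=-\lambda(w)\tau$. By \eqref{gauss}, $C$ vanishes on $\ker\lambda$. Hence $C=\eta\wedge\Pi$ with $\eta=-2\lambda$ and $\Pi\colon\ker\eta\to V$. The equation for $\tau_a^2$ gives $\eta\Pi=0$ and $\Pi^2=\Pi$. Extending $\Pi$ by zero, we obtain (I).

The next three lemmas deal with $\dim\Delta=2$ and $3$, and finish the proof of Proposition \ref{structure}.

\begin{lemma}\label{two}
If $\dim\Delta=2$, then $\dim E=3$ and $\rho(S^2E)=E\otimes\pi$.
\end{lemma}

\begin{proof}
Here $\Delta_a=\Delta$. So \eqref{FE} gives $\rho(\omega^2)\in\spn(\omega,\tau)\otimes\pi$ for generic $\omega\in\Delta$.

\smallskip\noindent\emph{Case 1: $\rho(\omega^2)$ has rank two for generic $\omega$.}
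It then has rank one on only finitely many lines of $\Delta$, so Lemma \ref{liouville} applies. Thus $\rho$ embeds $S^2E$ in $E\otimes\pi$, and we only have to exclude $\dim E=2$. In that case the lemma gives $\rho_w(\tau\xi)=-\tau_w\xi$ for $\xi\in E$. By \eqref{FE}, the part of $D$ that is bilinear in $u,w$ is
\[
\tau_ux_w+2\rho_w(\tau x_u)=-\tau_u\tau_w\tau+2\tau_w\tau_u\tau .
\]
It is symmetric, so $\tau_u\tau_w\tau=\tau_w\tau_u\tau$. Choose $w\neq0$ with $\tau_w\tau\in\C\tau$. Then $\tau_w$ is scalar on $E=\spn(\tau,\tau_a\tau)$. So the eigenlines $\C b_1,\C b_2$ do not depend on the generic $a\in\pi$. Hence $\rho(b_1b_2)=0$, which is absurd.

\smallskip\noindent\emph{Case 2: $\rho(\omega^2)=y\otimes v$ has rank one.}
We show that this is impossible. For generic $\omega$ we have $\spn(y,\omega)=\spn(\tau,\omega)$, and this is a plane. The tensors $y\otimes v$ span at least $2\dim E-1$ dimensions. Hence $[v]$ is not constant, and the vectors $y$ span $E$. In particular $E\subset V^0$. For fixed generic $v$, Lemma \ref{generic}(c) shows that $\spn(y,\omega)$ stays fixed as $\pi\ni v$ moves. Therefore
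\begin{equation}\label{imtau}
\im\tau_v\subset\spn(y,\omega).
\end{equation}

By \eqref{gauss}, $\rho(\tau^2)$ is a section of $V^0\otimes\cS(2)$. Factor it as $p\otimes v_0$, where $v_0$ is a section of $\cS(j)$ without divisorial zeros, and $j=1$ or $2$. The closure of the image of $[v_0]$ meets every line. So it is $\PP V$ or an irreducible hypersurface. A hypersurface on which one can rationally choose a point of each generic line is a hyperplane, and then $j=1$. Thus if $j=2$, the vector $p$ is constant and the linear space $P(p,V)$ consists of squares. It then has dimension at most one, contrary to injectivity.

So $v_0=\eta\wedge\id$ for some $\eta$. By \eqref{gauss}, $C$ vanishes on $H=\ker\eta$, that is, $C=\eta\wedge\Phi$. For $b\in H$ and $\eta(a)=1$ we have $P(p(a,b),b)=\frac14(\Phi b)^2$. By injectivity $p(a,b)$ does not depend on $a$, so $6p=\eta\wedge N$ for some $N\colon H\to V$.

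We claim that $E$ is a plane independent of $\pi$. By \eqref{imtau}, $\Phi$ has rank at most two, and if its rank is two then $E=\im\Phi$. Otherwise $\Phi=m\otimes e$ with $m\in H^*$ and $e\in V^0$. The bracket then satisfies the Jacobi identity, so \eqref{x} and \eqref{jac} give
\begin{equation}\label{rankone}
X_kC=\tfrac12[k,C]+\eta(k)\,\eta\wedge N,\qquad P(Nb,b)=\tfrac32m(b)^2e^2\quad(b\in H).
\end{equation}
Let $H'=\ker m$, which is the kernel of $C$. Take $a,b_1$ with $\eta(a)=1$, $b_1\in H$ and $m(b_1)=1$. Let $b$ be a section of $H'$ over $Z$. Differentiating $C(\cdot,b)=0$ along $X_a$ gives $Nb=m'(b)e$ for a linear form $m'$ on $H'$, and $X_ab\equiv-m'(b)b_1$ modulo $H'$.

Suppose $m'\neq0$. The second equation in \eqref{rankone} gives $P(e,H')=0$ and $P(Nb_1,b)=-m'(b)P(e,b_1)$. Now differentiate $P([a,b_1],b)=0$ along $X_a$. The term $(X_aP)(e,b)$ vanishes by \eqref{trans}, and we get $P(Nb_1,b)=m'(b)P(e,b_1)$. Hence $P(e,H)=0$, contrary to injectivity.

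So $m'=0$. Then $H'$ is constant on $Z$, and for $b\in H'$ the field $X_b$ commutes with the whole frame. Replacing $w$ by $w+b$ in Lemma \ref{triangle} changes none of $\delta(u,w)$, $\alpha(u,w)$, $\alpha(w,u)$. Hence $P(V^0,H')=0$. By \eqref{proj}, $V^0\cap H'=0$, so $E=V^0$ is a plane. This proves the claim.

The maps $P(\cdot,v)\colon E\to S^2V/S^2E$ now have rank at most one. They are not all zero, since $P$ is injective on $E\otimes\pi$. Their kernels $\C y$ vary with $v$, so they have a common image. Hence we may take $y=Yv$ with $Y\colon V\to E$ linear and onto. The quadratic map $P(Yv,v)$ takes values in squares of varying direction. So $P(Yv,v)=(Gv)^2$ with $G\colon V\to E$ linear and onto, and necessarily $G=G_1Y$ with $G_1\in GL(E)$. By \eqref{proj}, $Y|_E$ is a scalar. If it is zero, polarization gives $P(E,E)=0$, which is false. Otherwise \eqref{proj} shows that $G_1$ is a scalar, so $y\in\C\omega$. This is also false.
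\end{proof}

\begin{lemma}\label{three}
If $\dim\Delta=3$, then $\dim E=3$ and $\rho(S^2E)=E\otimes\pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{generic}(c), $\Delta=E$. The same lemma, applied to the cone generated by all the $D(u,w)$, gives $D(u,w)\in E$. Let $Y$ be the left support of $\rho(S^2E)$. We assume $Y\not\subset E$ and derive a contradiction to Lemma \ref{generic}(b). Each $\nu\in Y^*$ defines a form $\nu\rho_w(\omega^2)$ of bidegree $(1,2)$ on $\PP\pi\times\PP E$, and this form determines $\nu$.

\smallskip\noindent\emph{Step 1.} Let $Y_u\subset Y\cap J_uE$ be the span of the $\rho_w(D(u,w)^2)$ as $w$ varies. Let $s$ be its codimension in $Y$ for generic $u$. We show that $s=1$. Letting $u\to0$ shows that $s\geq1$, and clearly $\dim Y\leq s+3$.

The annihilator of $Y_u$ vanishes on the closure of $\{([w],[D(u,w)])\}$. This is an irreducible surface which dominates both factors. If $s\geq2$, its equation $m^u$ has bidegree $(1,1)$. The annihilator is then $m^uN_u$, with $N_u\subset E^*$ of dimension $s$. View $m^u$ as a surjection $E\to\pi^*$; its kernel is $\C D_u$.

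Take generic $u_1,u_2,u_3$ and a relation $\sum m^{u_i}n_i=0$ with $n_i\in N_{u_i}$. The points $[D_{u_i}]$ are generic in $\PP E$. So $m^{u_1}$ and $m^{u_3}$ take independent values at $D_{u_2}$, and similarly for the other indices. Hence $n_i(D_{u_j})=0$ for $j\neq i$. There is therefore no non-zero relation if $s=2$, and at most one up to scale if $s=3$. This gives $\dim Y\geq6$ and $\dim Y\geq8$ respectively, a contradiction.

Letting $u\to0$, we see that $Y'=Y\cap E$ is a hyperplane in $Y$. Choose $q\in Y\setminus E$, and $\nu\in V^*$ with $\nu(E)=0$ and $\nu(q)=1$. Put
\[
E'=E+\C q,\qquad Q_w(\omega)=\nu\rho_w(\omega^2),\qquad y_w=D_w-\tau=\rho_w(D_w^2)\in Y' .
\]
Since $Q_w(D_w)=0$, the curve $\PP\Delta_a$ is a line or a conic. In the first case $Q_w=m_w\cdot l$, where $l\in E^*$ and $m_w$ is the equation of $\Delta_w$. By the symmetry of $D$ and \eqref{FE}, the part of $D$ that is linear in $u$ is
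\begin{equation}\label{dot}
\dot D=(1+L_w)\rho_u(D_w^2)\in E .
\end{equation}

\smallskip\noindent\emph{Step 2.} We show that $\nu(L_uy_w)\not\equiv0$. In the line case, apply $\nu$ to the first equation of \eqref{FE} and take the part linear in $u$. This gives $\nu(\tau_uy_w)=-m_w(\dot D)\,l(D_w)$. Here $\dot D=x_u+O(|w|)$. Also $x_u\notin\C\tau$ for generic $u$, since otherwise \eqref{FE} would give $\Delta=\C\tau$. So the right side is not identically zero.

In the conic case we first show that the $y_{ta}$ span $Y'$. The squares of $\Delta_a$ span five dimensions, and $\dim\ker(\rho_a|_{S^2E})\leq3$ by Lemma \ref{generic}(b). So if the $y_{ta}$ do not span $E$, they span a plane, and $\rho(S^2E)\supset F_a\otimes a$ with $\dim F_a=3$. Comparing three generic vectors $a$ gives $F_a=Y$. Then $\dim Y'=2$, as required. If now $\nu L_w$ vanished on $Y'$ for all $w$, then \eqref{dot} would give $Q_u(D_w)\equiv0$, that is, $Q=0$.

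\smallskip\noindent\emph{Step 3.} Put $\cP=P(V,\pi)$. For $\xi\in V$ and $w\in\pi$, deform $\pi$ by $v\mapsto v+\epsilon\langle v,w\rangle\xi$. Let $\psi_{\xi,w}\colon E\to V/E$ be the resulting variation of $E_\pi$; it is bilinear in $\xi$ and $w$. Differentiating $P\rho(\omega^2)=\omega^2$ and $L_w\pi\subset E_\pi$ gives
\begin{equation}\label{vary}
P(\rho_w(\omega^2),\xi)\equiv2\,\omega\cdot\psi_{\xi,w}\omega\pmod{\cP},\qquad
\psi_{\xi,w}D_w\equiv-L_w\xi\pmod E .
\end{equation}
We claim that $L_wY\subset E'$. Since $(1+L_w)Y_w\subset E$, for $\xi\in Y$ we can write
\[
(1+L_w)\xi\equiv\nu_w(\xi)\,q_w\pmod E,\qquad \nu_w=\nu(1+L_w),\quad q_0=q .
\]
We must show that $q_w\in V/E$ is constant. By Step 2, $\nu_w$ is not identically zero on $Y'$.

Suppose first that the hypothesis of Lemma \ref{liouville} holds. Then the $y_w$ span $E$, so $Y'=E$ and $J_wE\subset Y$. Moreover $L_w$ is a linear combination of the $J_{tw}-1$, because these span the polynomials in $\tau_w$ without constant term. Hence $L_wE\subset E'$, and $q_w=q$.

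Otherwise $\Delta_a$ contains some $\omega\neq0$ with $\omega^2\in P(V,a)$. By Lemma \ref{generic}(c), $\omega$ stays in $E_\pi$ as $\pi\ni a$ moves, so $\psi_{\xi,a}\omega=0$. By \eqref{vary}, the components of all the $L_{ta}\xi$ modulo $E$ then lie in one space $\mathcal F$ of functions of $t$. This space has dimension $1$ in the line case and $2$ in the conic case. The functions $\nu_{ta}(\xi)$ with $\xi\in Y'$ span $\mathcal F$. Indeed they are not all zero. In the conic case they are not all proportional, since $\nu_{ta}(y_{ta})=0$ by \eqref{dot} and the $y_{ta}$ span $Y'$. So multiplication by each component of $q_{ta}$ preserves $\mathcal F$, and these components are constant.

\smallskip\noindent\emph{Step 4.} Let $S$ be a linear form on $S^2V$ which vanishes on $\cP$. As $S^2E\subset\cP$, the form $S\circ P$ is skew on $E$. By \eqref{vary} and Step 3,
\[
S(P(y_u,y_w))=-2\,S(D_uq)\,\nu(L_uy_w).
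\]
By Step 2, skewness determines the function $u\mapsto S(D_uq)$ up to a constant factor. So the restrictions of all such $S$ to the $9$-dimensional space $EE'$ are proportional, and $\dim(\cP\cap EE')\geq8$.

For $\xi\in Y$ we have $\psi_{\xi,w}D_w\equiv0$ modulo $E'$. In the line case this gives $\psi_{\xi,w}\equiv m_w\otimes\phi(\xi)$ for a linear map $\phi\colon Y\to V/E'$. In the conic case it gives $\psi_{\xi,w}\equiv0$, and we set $\phi=0$. Let $k$ be the rank of $\phi$, and let $\hat E\supset E'$ be the preimage of $\im\phi$.

We now work modulo $\cP+EE'$. By \eqref{vary}, $P(Y,Y)$ is the image of $E\hat E$, and it contains $q^2$. Also $P(y_w,Y)=0$, and hence $P(Y,y_w)=0$. The $y_w$ span at least two dimensions, so together with one more vector $\xi_0$ they span $Y'$. Thus $P(Y,Y)$ is spanned by $q^2$ and $P(\xi_0,q)=-P(q,\xi_0)$. If $k=1$, then either $\phi(\xi_0)=0$ or $P(Y,Y)=P(Y,\xi_0)$, and in both cases the dimension is at most one. If $k=0$ it is zero. So $\dim P(Y,Y)\leq k$ in all cases.

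The space $E\hat E+\C q^2$ has dimension $3k+1$ modulo $EE'$. Therefore
\[
\dim(\cP\cap S^2\hat E)\geq8+(3k+1)-k=2\dim\hat E+1,
\]
which contradicts Lemma \ref{generic}(b).
\end{proof}

\begin{lemma}\label{plane}
If $\dim E_\pi=3$ and $\rho(S^2E_\pi)=E_\pi\otimes\pi$, then {\rm(II)} holds.
\end{lemma}

\begin{proof}
Assume that (II) fails. The space $E_\pi\subset V^0$ is spanned by Taylor coefficients of $D_w$, so it depends rationally on $\pi$. It is not constant, for then it would be tight. Let $-j$ be its degree on a generic line of the Grassmannian. Since $P\colon E\otimes\cS\to S^2E$ is generically bijective, $-2j-3\leq-4j$. So $j=1$, and the Pl\"ucker vector of $E_\pi$ is linear in $a\wedge b$.

\smallskip\noindent\emph{Step 1: $E_\pi=\pi+\C e$ for a fixed vector $e$.}
For fixed $a$, the $E_\pi$ with $\pi\ni a$ form a linear space in $\mathrm{Gr}(3,V)$. So either they all contain a plane $E_a$, or they are the hyperplanes $\ker\lambda$ of a $4$-space $F$, with $\lambda$ in a subspace $\Lambda\subset F^*$ of dimension at least $3$.

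In the second case $\lambda\ct P(\xi,a)=\lambda(\xi)\chi$ for $\xi\in F$. Here $\chi$ is independent of $\lambda$ by linearity, and $\Lambda(\chi)=0$ by symmetry. Thus $P(E_\pi,a)\subset\Lambda^\perp\cdot E_\pi$, where $\Lambda^\perp\subset E_\pi$ has dimension at most one. The same holds for $b$. So $\dim P(E_\pi,\pi)\leq5$, which is false.

We are therefore in the first case, and $P(E_a,a)\subset S^2E_a$. By injectivity $E_a$ is not constant, so $E_\pi=E_a+E_b$. The planes $E_a$ meet pairwise and do not lie in one $3$-space. Hence they contain a common line $\C e$. The rational map $a\mapsto E_a/\C e$ sends a generic line to a line, with degree one. So it comes from a linear map $G\colon V\to V/\C e$.

The sum $F\subset V^0$ of all the $E_\pi$ satisfies $P(F,V)\subset S^2F$. Hence $F=V$, and $G$ is onto. Let $e'$ span $\ker G$. Replacing $a$ by $a+e'$ gives $P(E_\pi,e')\subset S^2E_\pi$. So, modulo $eV$, the linear function $P(\xi,e')$ of $\xi$ is a multiple of $\xi^2$, and is therefore zero. Taking $\xi=e'$ gives $e'\in\C e$. Thus $P$ induces a projection $\bar P$ for $V/\C e$, and $G$ induces an automorphism of this space. We have $\bar P(Ga,a)=\kappa(Ga)^2$ with $\kappa$ constant, that is, $\bar P(Ga,a-\kappa Ga)=0$. By Lemma \ref{generic}(a), $G$ is a scalar. This proves Step 1.

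\smallskip\noindent\emph{Step 2.}
Since $[a,b]\in E_\pi$ and $P(a,b)\in S^2E_\pi$, there are $1$-forms $\eta,\eta'$ and $2$-forms $\sigma,\mu$ with
\[
C=\eta\wedge\id+\sigma\,e,\qquad P=P_0+e\cdot(\eta'\wedge\id)+\mu\,e^2 .
\]
Put $r=\eta'(e)$ and $\ell=\mu(e,\cdot)-\eta'$, so that $P(e,v)=(1+r)ev+\ell(v)e^2$. Injectivity gives $r\neq-1$ and $P\neq P_0$. Evaluated on $(a,b)$ and taken modulo $S^2E_\pi$, equation \eqref{trans} reads
\[
X_ke\cdot(2\eta'\wedge\id+4\mu\,e)\equiv-k\cdot(2\eta\wedge\id+(1+r)\sigma\,e).
\]
So $k\mapsto X_ke$ preserves every $E_\pi$, and $X_ke\equiv\gamma k$ modulo $e$ for a function $\gamma$. Then $\eta=-\gamma\eta'$ and $(1+r)\sigma=-4\gamma\mu$. As $C\neq0$, we have $\gamma\neq0$, and we rescale $e$ so that $\gamma=1$. Write $de=\theta+\varphi e$. Then $d^2e=0$ gives $\varphi=-\eta$ and $d\eta=-\sigma$.

Modulo $e$, the endomorphisms $w\mapsto[w,[a,b]]$ and $w\mapsto X_w[a,b]$ of $\pi$ now have traces $2r\sigma(a,b)$ and $(3+r)\sigma(a,b)$. By \eqref{x}, $w\mapsto x_w$ has trace $-\frac12\sigma(a,b)$.

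Let $S$ be the linear form on $S^2E_\pi$ with $S(e^2)=1$ which vanishes on $S^2\pi$ and on $P(e,\pi)$. With $\sigma_e=\sigma(e,\cdot)$, and with all $2$-forms evaluated on $(a,b)$, we find
\[
S(P(a,b))=-\tfrac14\big((1+r)\sigma+\eta\wedge\sigma_e\big),\qquad
S(\tau^2)=\tfrac14\sigma\big(\sigma+\tfrac12\eta\wedge\sigma_e\big).
\]
The first number is non-zero because $P(E_\pi,\pi)=S^2E_\pi$. So $\sigma\neq0$. By \eqref{gauss}, $S(\tau^2)=\frac12\sigma\,S(P(a,b))$, which is
\[
(3+r)\sigma=-2\,\eta\wedge\sigma_e .
\]
Contracting with $e$ gives $(3-r)\sigma_e=0$. Hence $r$ is the constant $3$ or $-3$.

On the other hand, differentiate $P(e,v)\equiv(1+r)ev$ modulo $e^2$ along $X_e$. We have $X_ee\in\C e$, and \eqref{trans} gives $(X_eP)(e,v)=-P([e,v],e)\equiv r(1-r)ev$. So $X_er=r(1-r)$. This contradicts $r=\pm3$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local}}

We now let $z$ vary.

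\begin{lemma}\label{model}
Case {\rm(I)} of Proposition \ref{structure} does not occur.
\end{lemma}

\begin{proof}
In case (I) we can write $C=h\,l_0\wedge\Pi$, where $l_0\in V^*$ and $\Pi$ depend only on $z$, and $dh=2h^2\theta_{l_0}$. Choose a local holomorphic vector field $l_1\neq0$ on $M$ with $l_1\Pi=l_1$, and put $r^2=-1/h$. Then $d\theta=-C$ gives
\[
\theta_{l_0}=r\,dr,\qquad\theta_{l_1}=r\,dy
\]
for a holomorphic function $y(z,\zeta)$. Choose $e_0\in\ker\Pi$ and $e_1\in\im\Pi$ with $l_0(e_0)=l_1(e_1)=1$. The fields $X_{e_0},X_{e_1}$ are tangent to a surface in $Z$. On it $r,y$ are coordinates, and the two fields are $r^{-1}\partial_r$ and $r^{-1}\partial_y$.

For constants $p,q$ put $l=pl_0+ql_1$ and $s=pr+qy$. Then $\theta_l=r\,ds$, and $\partial_l(\theta_l)=r\beta$ with
\[
\beta=r^{-1}(\partial_lr)\,ds+d(\partial_ls).
\]
Restrict $\beta$ to the surface. By \eqref{zder} and \eqref{proj}, its symmetrized derivative in the coordinates $r,y$ is $-cr\,ds^2$. Hence
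\begin{equation}\label{beta}
\beta=-c\,(rs\,ds-\tfrac12s^2dr)+\kappa,
\end{equation}
where $\kappa$ has affine coefficients. Write $r^{-1}\partial_lr+2crs=p\psi_0+q\psi_1$. Applying $d$ to \eqref{beta} shows that $d(p\psi_0+q\psi_1)\wedge ds$ is constant for all $p,q$. So $\partial_y\psi_0$, $\partial_r\psi_1$ and $\partial_r\psi_0-\partial_y\psi_1$ are constant, and $\psi_0$ is affine.

Now take $l=l_0$. Then $\partial_lr=-2cr^3+r\psi_0$, so $\beta=-8cr^2dr$ up to affine terms. But \eqref{beta} gives $-\frac12cr^2dr$. Thus $c=0$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{local}]
By Proposition \ref{structure} and Lemma \ref{model}, $V^0$ contains a tight subspace $E$, of some fixed dimension $t$, on a non-empty open set. The existence of a tight subspace of dimension $t$ is a Zariski closed condition on $P$. By analyticity it holds at every point of $M$ and of its complexification.

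If $E$ and $E'$ are tight, then \eqref{proj} gives $EE'\subset S^2E+S^2E'$, so one contains the other. Thus $E$ is unique, and hence continuous. Note that $P$ induces a projection $\bar P$ for $Q=V/E$. An infinitesimal deformation $\phi\colon E\to Q$ of $E$ as a tight subspace satisfies $\bar P(\phi e,\cdot)=0$, so $\phi=0$. By the implicit function theorem, $E$ is holomorphic in $(z,\zeta)$.

Let $\phi_a\colon E\to Q$ be the derivative of $E$ along $X_a$, with $a$ generic, and let $e$ be a section of $E$. Differentiate the relation $P(e,a)\in S^2E$ along $X_a$. By \eqref{trans},
\[
P([a,e]+X_ae,a)\equiv2(\phi_a\otimes1)P(e,a)\pmod{S^2E}.
\]
Reducing modulo $EV$ and applying Lemma \ref{generic}(a) to $\bar P$, we get $[a,e]+X_ae\in E$. So the left side vanishes, and $P(E,a)\subset S^2(\ker\phi_a)$. By Lemma \ref{generic}(a) and (b), $\phi_a=0$. Thus $E$ is independent of $\zeta$, and $[V,E]\subset E$. Now \eqref{trans} with $i=e$ gives $P([k,j],e)\in S^2E$. Hence $[k,j]\cdot e\in S^2E$, and $[k,j]\in E$.

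So $E$ is a holomorphic subbundle of $T^*M$ which contains the values of $C$. Its annihilator is the required subbundle of $TM$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By \cite{BG,ADM,QT1} we may assume $n\geq4$. Suppose that $g$ is not K\"ahler. Let $E$, $Q$ and $t$ be as in the last proof, and put $f=n-t$.

\smallskip\noindent\emph{Step 1.}
Let $l$ be a local holomorphic vector field annihilating $E$, and put $\lambda=\nabla_ll$. We show that $\lambda|_E=0$ and that $\bar P$ is symmetrization.

The form $\theta_l$ is closed for every $z$, so $\theta_\lambda=\partial_l(\theta_l)$ is closed. This means that
\[
\beta(a,b):=\lambda([a,b])=X_a\lambda(b)-X_b\lambda(a).
\]
By \eqref{zder}, $X_a\lambda(b)$ vanishes if $a$ or $b$ lies in $E$. By \eqref{trans} it is constant on $Z$. So $\lambda|_E$ is constant, and $\beta$ is a constant $2$-form on $Q$.

Modulo $E$, $\theta$ is the differential of a map $Z\to Q$ which sends the integral curves of the $X_a$ to straight lines. The vector $\delta(u,w)$ is the integral of $\theta$ around the triangle with vertices $o,\exp u,\exp w$. Evaluating $\lambda$ at $o$, Stokes' theorem gives $\lambda(\delta(u,w))=-\frac12\beta(u,w)$. The equation for $\Psi$ gives $\lambda J_u=\lambda+\frac12\beta(u,\cdot)$. Hence $\lambda(\alpha(u,w))=0$, that is, $\lambda(V^0)=0$. Since $E\subset V^0$ on an open set, $\lambda|_E=0$ everywhere by analyticity. Then $\beta=0$, and \eqref{zder} shows that $\bar P$ is symmetric.

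\smallskip\noindent\emph{Step 2.}
We return to $M$. The map $a\mapsto X_a$ identifies $T^*M$ with $T^{0,1}M$. So we may regard a smooth bundle map defined on $T^*M$ as a bundle-valued $(0,1)$-form. The form $a\mapsto P(a,\cdot)$ is locally $\bar\partial A$, so it is $\bar\partial$-closed. Let $\varepsilon$ be the form given by the projection $T^*M\to Q$.

For $e\in E$ we have $P(a,e)\equiv2ae$ modulo $S^2E$. Hence there is a unique decomposition
\[
P(a,e)=B(a)e+h(a)\cdot e,
\]
where $B(a)\in\Hom(E,S^2E)$ is trace-free and $h(a)\in T^*M$. It comes from a direct sum of holomorphic bundles, so $B$ and $h$ are $\bar\partial$-closed. The form $h$ projects to $2\varepsilon$.

We claim that the $\det Q$-valued form $\varepsilon^f$ is $\bar\partial$-exact. Let $\hat\nabla$ be the torsion-free part of $\nabla$. For a holomorphic section $e$ of $E$, let $\Sigma e$ be the image of $\hat\nabla e$ in $T^*M\otimes Q$. This is tensorial in $e$. By Step 1 its image in $Q\otimes Q$ is skew, so we may regard $\Sigma e$ as an element of $\Lambda^2T^*M/\Lambda^2E$. Locally $\hat\nabla e$ is the sum of a holomorphic tensor and $cAe$. Therefore $\bar\partial(\Sigma e)=c\,e\wedge\varepsilon$. The form $\Sigma e\wedge h^{f-1}$ takes values in
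\[
\Lambda^{f+1}T^*M\big/\big(\Lambda^2E\wedge\Lambda^{f-1}T^*M\big)=E\otimes\det Q,
\]
and its $\bar\partial$ is a non-zero constant times $e\otimes\varepsilon^f$. Taking the trace over $E$ proves the claim.

\smallskip\noindent\emph{Step 3.}
For a $(0,1)$-form $\Theta$ with values in $\Hom(E,S^2E)$, define a $\det E$-valued $(0,t)$-form by
\[
I(\Theta)=\int_{v\in E,\ |v|=1}(\bar v\ct\Theta v)^{t}\,dv .
\]
This expression is polynomial in $\Theta$ and $U(t)$-equivariant, hence $GL(t,\C)$-equivariant. So $I(\Theta)$ is $\bar\partial$-closed if $\Theta$ is.

Suppose that $\Theta(a)e=P(a,e)$ for all $a,e\in E$. Apply Lemma \ref{average} to the projection $P|_{E\otimes E}$. It shows that the average of $\det\big(a\mapsto\bar v\ct P(a,v)\big)$ equals its value $2^{1-t}$ for $P_0$. So $\varepsilon^f\wedge I(\Theta)$ is a non-zero constant multiple of the volume form, and
\begin{equation}\label{volume}
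\int_M\varepsilon^f\wedge I(\Theta)\neq0 .
\end{equation}

Assume first that $f\geq2$. The form $k(a)=\tr P(a,\cdot)\in T^*M$ is $\bar\partial$-closed. For $a\in E$ it equals $\frac{t+1}2h(a)$. Since $\bar P$ is symmetrization, $k$ projects to $(t+\frac{f+1}2)\varepsilon$. Hence
\[
h'=\tfrac4{f-1}\big(k-\tfrac{t+1}2h\big)
\]
is closed, vanishes on $E$, and projects to $2\varepsilon$. So $\Theta(a)e=P(a,e)-h'(a)\cdot e$ is a closed form to which \eqref{volume} applies. As $\varepsilon^f$ is exact, this contradicts Stokes' theorem.

Finally let $f=1$. For any $E$-valued $(0,1)$-form $\chi$, let $\Theta_\chi(a)e=B(a)e+\chi(a)\cdot e$. Then
\[
I(\Theta_\chi)=\sum_{j=0}^tw_j\wedge\chi^{t-j},
\]
where $w_j$ is an equivariant polynomial of degree $j$ in $B$ with values in $\Hom(\Lambda^{t-j}E,\det E)=\Lambda^jE$. In particular $w_j$ is closed. Take $\chi$ to be the orthogonal projection onto $E$ followed by $h$. Then \eqref{volume} applies to $\Theta_\chi$. Since $h-\chi$ has rank one and projects to $2\varepsilon$,
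\[
w_j\wedge h^{n-j}=2(n-j)\,\varepsilon\wedge w_j\wedge\chi^{t-j}.
\]
Since $\varepsilon$ is exact, $h$ is cohomologous to an $E$-valued form. As $\Lambda^nE=0$, the left side has integral zero for every $j$. This again contradicts \eqref{volume}.

Hence $g$ is K\"ahler. The last assertion of the theorem is the classification of complex space forms of positive curvature.
\end{proof}

\end{document}
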